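# Embeddability in closed orientable 3-manifolds is decidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an algorithm that decides whether a given compact 3-manifold, or a given finite 2-complex, embeds in a given closed orientable 3-manifold. This was previously known when the target is the 3-sphere.

## 1. Introduction

Fox [Fo] proved that a compact connected 3-submanifold of S³ can be re-embedded so that its complement is a union of handlebodies. Ozawa and Shimokawa [OS] realised this re-embedding by Dehn surgery. Behind these results is a basic question: which 3-manifolds M embed in a given 3-manifold N?

The best previous algorithmic results are as follows.

- Jaco and Sedgwick [JS] recognised knot exteriors in S³. Tonkonog [To] decided whether M embeds in some unspecified homology sphere.
- Matoušek, Sedgwick, Tancer and Wagner [MSTW] proved that embeddability in S³ is decidable, and raised the problem for other targets. It is already NP-hard for S³ [dMRST].
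- For manifolds whose boundaries consist of tori, a 2025 algorithm decides whether one is a Dehn filling of another; see [BD, Theorem 2.5(2)].

Belletti and Detcherry [BD] pose the general embedding problem, and list the S³ algorithm and the Dehn filling algorithm as partial answers. We solve the problem for every closed orientable target.

**Theorem 1.** There is an algorithm that, given triangulations of a compact oriented 3-manifold M and a closed connected oriented 3-manifold N, decides whether M has an orientation-preserving embedding in N.

There is no restriction on ∂M, and N is part of the input. Trying all orientations of M gives the unoriented version.

**Corollary 2.**

(a) It is decidable whether a finite 2-complex embeds piecewise linearly in a given closed orientable 3-manifold.

(b) There is a computable function f with the following property. If M and N have m and n tetrahedra and M embeds in N, then M is homeomorphic to a subcomplex of a triangulation of N with at most f(m,n) tetrahedra.

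*Proof.* A 2-complex has a computable finite list of orientable thickenings [To, Lemma 1.8], which gives (a). For (b), run the algorithm on all inputs of the given sizes, and search for a triangulation whenever the answer is yes. ∎

Part (b) is an effective re-embedding theorem for arbitrary N. We do not treat targets that are non-orientable or have boundary, and we give no useful running time.

**Method.** As in [MSTW], we repeatedly enlarge M inside N, in one of finitely many ways, so as to simplify its boundary. Their enlargements come from planar surfaces given by thin position in S³. We instead drill a link J out of M and study the geometry of N − J.

Suppose the complement of M has no short meridian. A counting argument then shows that a fixed family of singular surfaces filling N meets J boundedly often. It also shows that short loops in the complement of M that die in N already die in that complement. Together these facts bound the volume of a hyperbolic piece of N − J, and we add that piece to M.

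The counting is related to the average length estimates of [JS, MSTW] and to Lackenby's work on attaching handlebodies [La]. Section 4 is in the spirit of [RY] and of the Dehn filling algorithm above.

## 2. Conventions and the induction

Three-manifolds are compact and oriented, but may be disconnected. Embeddings and homeomorphisms preserve orientation. A surface is *incompressible* if it has no embedded compressing disc. For one-sided surfaces this is weaker than π₁-injectivity. The letter κ denotes universal constants.

A number is *bounded* if it is at most a computable function of the input (M,N). An object is *bounded* if, up to homeomorphism, it belongs to a finite list computable from the input. Bounds never depend on the embedding.

We use geometrization and the standard algorithms [Ma, Ku]. They find essential spheres and discs, characteristic decompositions, Seifert invariants and hyperbolic structures. They also solve the oriented homeomorphism problem, including for Haken manifolds with labelled boundary components.

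The *holes* of M ⊂ N are the closures of the components of N − M. The *complexity* of M is the lexicographically ordered pair (h,t). Here h is the sum of genus − 1 over the boundary components of genus at least 2, and t is the number of boundary tori.

Let M̂ be M with its boundary spheres capped off. Call M *reduced* if it has no closed component, ∂M is incompressible, and M̂ is irreducible.

**Proposition 3.** Let M ⊂ N be reduced. Then one of the following holds.

(i) There is a submanifold M′ ⊂ N of smaller complexity, with no closed component, such that M ⊂ int M′ and the pair (M′,M) is bounded. Here the components of ∂M are labelled.

(ii) ∂M consists of spheres and of tori that are incompressible in N.

Sections 3–6 prove this proposition. The next lemma deals with case (ii).

**Lemma 4.** If T ⊂ N is a disjoint union of boundedly many spheres and incompressible tori, then (N,T) is bounded.

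*Proof.* Cut along the spheres of T, and along further spheres missing T, and cap off. We obtain boundedly many irreducible summands of N, possibly including copies of S³. The pair is recovered by connected sums and self-sums. Each of these is determined by the complementary regions in which it is performed. So we may assume N is irreducible.

Unless N is flat or Sol, T is isotopic to a union of copies of JSJ tori and vertical tori in Seifert pieces. The vertical tori lie over multicurves in the base orbifolds. These have boundedly many types under homeomorphisms that fix the boundary and lift.

In the flat and Sol cases, T may also consist of copies of the fibre of a torus bundle or semibundle. A Sol manifold has one such torus up to isotopy. For flat manifolds there are finitely many monodromies and semibundle gluings up to equivalence. ∎

**Proof of Theorem 1, assuming Proposition 3.** If M has a closed component, this is the homeomorphism problem. Otherwise, an embedding partitions the components of ∂M according to the hole they face. We compute the set of all partitions that occur, by induction on complexity.

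First cut M along spheres to get M₁ with M̂₁ irreducible. This preserves the complexity. An embedding of M gives an embedding of M₁ in which each new pair of spheres is a block of the partition. Conversely, given such an embedding of M₁, join each pair by a 1-handle in its hole. This embeds M minus some balls. Drilling tunnels from these balls to ∂M gives a copy of M with the required partition. So we may assume M̂ is irreducible.

If ∂M compresses, then M = M₁ ∪ (1-handle), where M₁ has smaller complexity. An embedding of M₁ extends to M exactly when the two feet of the handle face the same hole. Removing an arc does not disconnect a hole, so the partitions for M₁ determine those for M.

Now let M be reduced. For each of the finitely many pairs in Proposition 3(i), compute the partitions for M′ by induction. Each determines a partition for M. For case (ii), list the pairs of Lemma 4, and test which unions of complementary regions are homeomorphic to M, and with which labellings. Every partition found is realised, and Proposition 3 shows that none is missed. ∎

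## 3. Singular surfaces

A *singular surface* is a piecewise smooth map of a compact oriented surface, possibly disconnected. Areas and intersections are counted in the domain. Write χ₋ for the sum of max(−χ,0) over the components.

A *compression* is a surgery along a simple closed curve of the domain whose image is null-homotopic. A *descendant* of a singular surface in N is obtained by homotopies rel boundary, compressions, and deletion of null-homotopic spheres. These moves do not increase χ₋.

**Lemma 5.** Let 0 < δ ≤ 1, and let Γ be a graph in a Riemannian 3-manifold. Suppose that each δ-ball centred on Γ is isometric to a ball in H³ and contains length at most ℓ of Γ. Let P be a singular surface with area A in the δ-neighbourhood of Γ.

Then there is an ambient isotopy, supported in that neighbourhood and moving points at most δ, after which P meets Γ in at most κℓδ⁻³A points.

*Proof.* This is the usual averaging argument. Take a maximal δ/10-separated subset of Γ, and the balls of radius δ/2 about its points. Colour the balls with a universal number of colours, so that balls of the same colour are disjoint.

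One colour at a time, apply in each ball a uniformly bilipschitz diffeomorphism supported there. Choose it to be a random translation of size at most ηδ, in normal coordinates, on the concentric ball of half the radius. For a small universal η, every point of Γ undergoes at least one full random translation.

Crofton's formula, summed over the balls, bounds the expected number of intersections with P by κℓδ⁻³A. Choose a good outcome and apply its inverse to P. ∎

Let U be irreducible with incompressible boundary. Let 𝒜 be a disjoint family of essential annuli and incompressible tori, cutting U into pieces. Call a piece *curved* if it has a complete finite-volume metric of curvature at most −1/2, with geodesic boundary, in which 𝒜 and the tori of ∂U correspond to hyperbolic cusps.

A *rectangle* in a piece is a singular disc whose boundary alternates between two spanning arcs of annuli of 𝒜 and two arcs in ∂U. It is *inessential* if it can be homotoped into one annulus, keeping the spanning arcs fixed and the other two sides in ∂U. All rectangles in curved pieces are inessential. An annulus of 𝒜 is *good* if all rectangles in one of its adjacent pieces are inessential.

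**Lemma 6.** Let K be a compact subset of the interiors of the curved pieces, and let P be a proper singular surface in U. By proper homotopies, compressions, boundary compressions, and removal of inessential spheres and discs, P can be changed so that:

(a) its area in K is at most κχ₋(P);

(b) it meets the cores of the good annuli in at most 6χ₋(P) points.

If 𝒜 contains no annuli, boundary compressions are not needed. In that case P may also have one extra boundary component, held fixed on a closed geodesic n-gon in a curved piece. Then (a) holds with χ₋(P) + n in place of χ₋(P).

*Proof.* Use the moves to minimise the number of components of the preimage of 𝒜, and discard spheres and proper discs. All curves and arcs of the preimage are then essential in 𝒜. No part of P cut along them is an inessential rectangle, since it could be pushed across 𝒜.

Give a part P₀ with a boundary arcs on 𝒜 the index ι = χ(P₀) − a/2. The indices add up to χ(P). None is positive, because 𝒜 is essential.

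If ι < 0, then a ≤ 6|ι|, and P₀ has a triangulation with at most κ|ι| triangles. Every arc on a good annulus is a side of such a part. Make each arc cross the core once, and move the closed curves off the core. This gives (b).

In a curved piece, the parts of index zero are annuli and tori, and can be homotoped off K. In each other part, push the boundary edges that lie on cusp annuli or tori deep into the cusps, and straighten the triangles. Horoballs and the geodesic boundary are convex, so the parts can be reconnected outside K. Each straight triangle has area at most 2π. This gives (a).

With an extra boundary component, the part containing it has index at most 1 and needs at most κn more triangles. ∎

Define a word in two letters by

w(a,b) = [c, a⁶⁰ c a⁻⁶⁰], where c = [a⁶⁰, b⁶⁰].

**In a torsion-free Kleinian group, w(a,b) = 1 implies that a and b commute.** Indeed, nontrivial elements commute exactly when they have the same fixed set at infinity, and an element preserving the fixed set of another commutes with it. Suppose a and b do not commute. Then c ≠ 1. If w = 1, then a⁶⁰ commutes with c, hence with b⁶⁰a⁻⁶⁰b⁻⁶⁰, hence with b⁶⁰. This is a contradiction.

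**Lemma 7.** There is a closed singular surface Σ in N, with χ₋(Σ) bounded, with the following property. If loops a and b with a common base point both miss one descendant of Σ, then w(a,b) is null-homotopic in N.

*Proof.* Say that Σ *crosses* a loop if, in some covering space of N, a lift of a component of Σ has odd intersection number with an elevation of the loop. The lift is compact, and the elevation is a circle or a proper line.

Crossing depends only on the free homotopy class of the loop. It passes to descendants, because compressions lift and preserve homology classes. So Σ crosses no element of H = ⟨a,b⟩.

Include in Σ the spheres of a prime decomposition, and tori cutting the irreducible summands into Seifert and hyperbolic pieces. An element acting without a fixed point on one of the dual trees is crossed. By Serre's lemma, applied first to the spheres and then to the tori, H is conjugate into the group of one piece. There are three cases.

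*The piece is Seifert with spherical or Euclidean base.* The 60th powers in the base orbifold group commute. So ⟨a⁶⁰,b⁶⁰⟩ is metabelian, and w(a,b) = 1.

*The piece is Seifert with hyperbolic base.* Include in Σ vertical singular tori over a finite filling family of closed geodesics of the base. The image of H in the base group then has no hyperbolic element, so it is cyclic. Thus H is metabelian.

*The piece is hyperbolic.* By Kahn–Markovic [KM] and Cooper–Futer [CF, Theorem 1.1], any two disjoint closed round discs in ∂H³ are separated by the limit circle of a closed quasi-Fuchsian surface subgroup. This surface crosses every element whose axis joins the two discs.

Every closed geodesic has a lift meeting a fixed ball, and the geodesics meeting that ball form a compact set. So finitely many such surfaces cross all loxodromic elements. Include them in Σ. Then H is abelian.

Only these last surfaces contribute to χ₋, and they can be found by search. The local-to-global principle for quasigeodesics certifies in finite time that a surface group is quasi-isometrically embedded, with explicit constants. Its boundary map can then be computed to any accuracy, so separation of two discs is certified by a winding number. Stop when the certified pairs of open discs cover the compact set of geodesics. ∎

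## 4. Torus boundary components

Let M be reduced, and ignore closed components of M̂. By characteristic submanifold theory and hyperbolization [Jo, Bon], a family 𝒜 of essential annuli and tori cuts M̂ into pieces of three kinds:

- *windows*, which are I-bundles over surfaces with χ < 0 that meet ∂M̂ in their horizontal boundary;
- Seifert pieces, in which 𝒜 and ∂M̂ are vertical;
- hyperbolic pieces with geodesic boundary, possibly empty.

Take 𝒜 minimal. Then Seifert pieces adjacent along a torus have different fibres, and no two windows are adjacent. Also, the meridian of a solid torus piece adjacent to a window crosses 𝒜 at least three times.

Fix a fibration of each Seifert piece. On each of its boundary tori, fix a coordinate r ∈ ℚ ∪ {∞} for slopes, with the fibre at ∞. Given R, call a slope on a torus of ∂M̂ *generic* in each of these cases:

1. The piece is hyperbolic, and the slope has length at least R on a fixed cusp section.
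2. The piece is Seifert, and r is finite with denominator at least R.
3. The piece is Seifert and meets ∂M̂ only in this torus, and r is finite with |r| ≥ R and denominator less than R. We call these slopes *twisting*.

On a component T² × I of M̂, no slope is called generic.

Up to homeomorphisms of M, the non-generic slopes form a computable finite set. Indeed, if a Seifert piece meets ∂M̂ elsewhere, twisting along a vertical annulus changes r by any integer. On T² × I all slopes are equivalent.

**Lemma 8.** For a computable R, every filling M̂(μ) of some boundary tori along generic slopes has the following properties.

(a) Its components with boundary are irreducible and have incompressible boundary. They are decomposed by the annuli and some of the tori of 𝒜, which remain essential and incompressible respectively. The frontier annuli of windows are good. The filled hyperbolic pieces are curved, with the metric unchanged on a prescribed compact set.

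(b) If h(M) = 0, no component in which a torus was filled belongs to a prescribed finite list of manifolds.

*Proof.* Below, "large" and "close" refer to computable estimates that improve without limit as R grows.

Suppose a filled Seifert piece is a solid torus bounded by a torus of 𝒜. Delete it, and regard its meridian as an *inherited* filling slope on its neighbour. Repeat as long as possible.

We claim that each inherited slope is close to, but different from, the fibre of the deleted piece. It is therefore long. If the neighbour is Seifert, it has large denominator and bounded absolute value there.

We prove the claim by induction. Before filling, the deleted piece was neither a solid torus nor T² × I. So one of its filling slopes is integral. This slope must be twisting. Hence all its other slopes are inherited, and have bounded absolute value. A meridian disc is horizontal, so its slope is a constant minus the sum of the filling slopes. This is finite and has large absolute value, which proves the claim.

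(a) Long fillings of hyperbolic pieces are curved, by the quantitative 2π theorem [FKP, Theorem 2.1], which changes the metric only in the cusps. No Seifert piece is filled along its fibre.

No filled piece is a solid torus bounded by a torus of ∂M̂, since this would require a twisting slope on a piece that meets ∂M̂ elsewhere. If a piece with frontier annuli becomes a solid torus, its exceptional fibre has large order. So its meridian crosses 𝒜 at least three times.

Innermost disc and outermost arc arguments now give irreducibility, incompressibility and essentiality. In a Seifert piece adjacent to a window, the boundary of a rectangle must be null-homotopic in its boundary torus. So the rectangle is inessential.

(b) Consider one filled component. We show that it has an invariant that cannot occur in the given list.

If a hyperbolic piece is filled, it becomes a JSJ piece with a very short geodesic, with computable bounds [HK].

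Suppose the component is a single closed Seifert piece. If one slope is twisting, the Euler number is large in absolute value. Otherwise all slopes have large denominators. Then there is an exceptional fibre of large order, and the base is not a sphere with at most two cone points. Neither can happen for a fixed manifold. (For lens spaces, the Euler number is at most |H₁| in absolute value.)

If a Seifert piece that retains some boundary has a slope of large denominator, the JSJ piece containing it has an exceptional fibre of large order.

In the remaining case, all slopes are twisting and nothing was deleted. Call a filled piece homeomorphic to T² × I a *neck*. On each boundary torus of every other piece, mark a slope. For a Seifert piece, mark the fibre. For a hyperbolic piece, mark a fixed slope that is not the fibre of its neighbour.

Crossing a neck applies a high power of the Dehn twist about its fibre. This takes slopes away from the fibre to slopes close to it and different from it. Adjacent fibres differ. So if all pieces are necks, the manifold is a torus bundle whose monodromy has large trace in absolute value.

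Otherwise, the marked slopes at the two ends of any chain of necks have large intersection number. Moreover, the pieces other than necks are the JSJ pieces, because their fibres do not match. This includes a filled piece that is a twisted I-bundle over the Klein bottle: its second fibre is the horizontal slope, which is close to its first fibre.

A fixed manifold has a computable finite set of candidates for the marked slopes. So there can be no neck. But then a filled piece has large Euler number relative to the marked slopes of its neighbours, which is again impossible. ∎

**Start of the proof of Proposition 3.** Cut N along the spheres of ∂M, and along enough spheres in the holes, and cap off. We obtain a union of connected summands of N that contains M̂ and has irreducible holes.

Any compact submanifold of a new hole can be moved off the capping balls, rel the boundary of the hole, once a small ball is removed from each of its components. So an enlargement of M̂ here gives an enlargement of M in N with the same complexity.

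The solid torus holes define a filling μ. If one of its slopes is not generic, attach the corresponding 2-handle to M. This gives (i). So assume that all slopes are generic. By Lemma 8(a), the remaining boundary tori are incompressible on both sides.

Suppose h(M) = 0. By Lemma 4, the components of M̂(μ) lie in a computable finite list that does not depend on R. Use this list in Lemma 8(b). It follows that μ is empty, so (ii) holds.

From now on h(M) > 0. Replace N by one summand containing a boundary component of genus at least 2. There are boundedly many possibilities for this summand. Write

N = Q ∪ W,

where Q is a union of components of M̂(μ), W is irreducible, and the tori of ∂W are incompressible in W.

An *improvement* is a submanifold of W, attached to the higher genus part of ∂Q, whose addition lowers h. We require it and its attachment to be bounded, up to homeomorphisms of Q supported in the windows. It remains to find an improvement.

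## 5. Two kinds of improvement

Let F be the union of the zero sections of the windows. It may be one-sided. Let G be the closure of the complement of the windows in Q. We regard Q as the union of G and an arbitrarily thin neighbourhood of F.

Let J ⊂ ∂G consist of ∂F together with a pants decomposition of the geodesic boundary of each hyperbolic piece, including a curve around each end. Then ∂G − J consists of pairs of pants, annuli, and the tori of ∂Q.

For a singular surface Σ in N with ∂Σ ⊂ int W, let k(Σ) be the least number of intersections of a descendant with J. There is a bounded C₀ such that, for Σ transverse to ∂Q,

**(1)** k(Σ) ≤ C₀ χ₋(Σ ∩ Q).

To see this, push J − ∂F into the interiors of the hyperbolic pieces of M̂. Take the compact set in Lemma 8(a) to contain a neighbourhood of these curves. Lemmas 6(a) and 5 control the intersections with them, and Lemma 6(b) controls those with ∂F. The moves on Σ ∩ Q produce descendants of Σ. In particular, boundary compressions and removals of discs are homotopies that push part of Σ out of Q.

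A *full multicurve* Δ ⊂ F is a maximal family of disjoint, pairwise non-isotopic, two-sided curves that are neither contractible nor peripheral. It cuts F into pairs of pants and Möbius bands.

Let Π(Δ) ⊂ ∂Q consist of J − ∂F and the two curves running alongside each component of ∂F ∪ Δ. It cuts the higher genus part of ∂Q into pairs of pants and annuli.

Let L be a bounded number, to be chosen in Section 6. A *short meridian* is an essential simple curve in ∂Q that bounds a disc in W and meets some Π(Δ) at most L times.

**Lemma 9.** A short meridian gives an improvement.

*Proof.* There are boundedly many Δ up to homeomorphisms of the windows fixing their frontiers. For fixed Δ, put Π = Π(Δ). The meridian is the image of one of boundedly many curves under a product of Dehn twists about Π.

Attach a collar, parametrised by [0,2], to the higher genus part of ∂Q. Drill out Π × {1}, and attach the 2-handle along the meridian at level 2. The Dehn twists extend over the drilled collar, as twists along Π × [1,2]. So the result is bounded. Drilling creates only tori, and the 2-handle lowers h. ∎

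**Assume from now on that there is no short meridian.** The loop theorem with boundary pattern [Jo, §2] produces an embedded disc without increasing the number of crossings with a given multicurve. Hence:

**(2)** A loop that is essential in ∂Q and null-homotopic in W crosses every Π(Δ) more than L times.

Let Y be the exterior of J in N, and put

S = (∂G ∪ F) ∩ Y.

This is a properly embedded surface. Its components have χ ≤ 0, and χ(S) is negative and bounded in absolute value. Cutting Y along S gives copies of G and W.

The surface S is incompressible towards G, since ∂Q is incompressible. A compression towards W would give a meridian disjoint from some Π(Δ). So S is incompressible. Since G and W are irreducible, so is Y.

If D is an embedded disc with D ∩ S = ∂D, then ∂D bounds a disc D′ ⊂ S. Replacing D′ by D is an isotopy of S across a ball. Call this a *swap*. Isotopies of S are ambient and carry Q along.

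Call a 3-submanifold X ⊂ Y *clean* if ∂X consists of tori and every curve of S ∩ ∂X is essential in both S and ∂X. Then S ∩ X is incompressible in X and has no disc components. Call X *negative* if χ(S ∩ X) < 0.

**Lemma 10.** Suppose X is clean and negative, misses the torus components of S, and (X, S ∩ X) is bounded. Then X ∩ W is an improvement.

*Proof.* The manifold X ∩ W is a union of components of X cut along S. It is attached to Q along copies of components of S ∩ X. The surface S ∩ X has boundedly many embeddings as an essential subsurface of the non-torus part of S, up to isotopy and homeomorphisms of the windows. So the attachment is bounded.

The boundary of Q ∪ X is obtained from ∂Q by deleting an essential subsurface with χ < 0 and inserting annuli and tori. It contains no spheres and has larger Euler characteristic. So h drops. ∎

**Lemma 11.** If Y contains a clean negative Seifert submanifold Θ, then there is an improvement.

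*Proof.* Take Θ connected. First suppose ∂Θ ≠ ∅.

*Case 1: S ∩ Θ has a boundary compressing disc D.* By incompressibility, the arc D ∩ ∂Θ crosses an annulus of T − S, for some torus T ⊂ ∂Θ.

If this annulus joins two distinct curves, the standard argument shows that the component of S ∩ Θ meeting D is a boundary-parallel annulus. Shrink Θ to exclude it, and start again.

Otherwise S ∩ T is a single curve. A regular neighbourhood X ≅ T² × I of T ∪ D then meets S in a standard once-punctured Möbius band. The new boundary curve is essential in its torus. If it were trivial in S, then Θ would be a solid torus meeting S in just a Möbius band, and so would not be negative. Hence Lemma 10 applies to X.

Case 1 always occurs if Θ is a solid torus, by an outermost arc in a meridian disc.

*Case 2: S ∩ Θ is boundary incompressible.* Choose vertical annuli cutting Θ into fibred solid tori. Make S ∩ ∂Θ vertical or transverse to the fibres, and minimise the intersections with the annuli. As in [Ha, §1.2], these intersections become fibres and spanning arcs. This step does not use two-sidedness.

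Let V₁, V₂, … be the complementary solid tori, slightly shrunk. Outside them, each component of S ∩ Θ is horizontal or vertical. Inside them it is incompressible, since fibres are nontrivial in π₁Θ.

If S ∩ ∂Vⱼ consists of meridians, then S ∩ Vⱼ consists of meridian discs, which we make horizontal. Remove all the other Vⱼ from Θ, obtaining Θ′.

The curves on the removed Vⱼ are nontrivial in π₁Θ. So Θ′ and the removed Vⱼ are clean, and one of them is negative. If it is a solid torus, use Case 1.

If Θ′ is negative, then S ∩ Θ′ is horizontal. It covers the base orbifold, which has Euler characteristic at most −1/42. The degree is therefore at most 42|χ(S)|. This bounds the topology of the base and the orders of its cone points. It also bounds the number of intervals into which S cuts a fibre. Lifting a triangulation of the base shows that (Θ′, S ∩ Θ′) is bounded. All components of S ∩ Θ′ have χ < 0, so Lemma 10 applies.

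*Closed Θ.* Choose a fibre f, taking a Heegaard core if Θ is a lens space. Minimise |S ∩ f|, and let Θ₁ be the exterior of f. Then S ∩ Θ₁ is incompressible. It has no discs or boundary-parallel annuli, because S has no spheres.

If S ∩ Θ₁ is boundary compressible, Case 1 enlarges the neighbourhood of f to a solid torus meeting S in a Möbius band. The complement of this solid torus is clean, negative and Seifert, and has boundary. So we are done.

Otherwise Θ₁ is not a solid torus, so Θ is not a lens space. Carry out the construction of Case 2 in Θ₁, and add the neighbourhood of f to Θ′. (If S misses f, simply use Θ₁.) If a boundary curve were trivial in S, an innermost one would bound a horizontal disc in Θ′. Then Θ′ would be a solid torus and Θ a lens space. So the pieces are clean, and we finish as in Case 2. ∎

## 6. The hyperbolic pieces

By Lemma 11, we may assume that no clean Seifert submanifold of Y is negative.

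Decompose Y along incompressible tori into Seifert and hyperbolic pieces, and make the pieces clean. Let Z be the union of the negative pieces. It is nonempty and hyperbolic.

Components of S ∩ Z with χ = 0 are boundary-parallel annuli and tori. Their regions of parallelism are Seifert, so they contain no component with χ < 0. Shrink Z to exclude these regions. Now every component of S ∩ Z has χ < 0.

Give Z its complete hyperbolic metric. Remove suitable cusp neighbourhoods, and Margulis tubes about sufficiently short geodesics, so that the remainder X₀ has universally bounded geometry. Call the removed components *thin parts*. By [Bo], X₀ has a triangulation whose tetrahedra are uniformly bilipschitz to a regular one. In particular their volumes are bounded below, and valences are bounded.

Our aim is to bound the number of tetrahedra in a component of X₀.

### Step 1. Putting S in bounded position

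Make the pairs of pants in S ∩ Z totally geodesic [Ad]. Far down the cusps, modify the metric so that it has nonpositive curvature and ends in flat totally geodesic tori. Make the boundary curves of S ∩ Z geodesic on these tori.

We use the existence theorem for least area surfaces in an isotopy class ([HS, Theorems 5.1 and 6.12]; see also [MSY]). It says that in a compact orientable irreducible manifold with sufficiently convex boundary, an incompressible surface has a least area representative rel boundary, or is closed and collapses to a double cover of a one-sided minimal surface. The theorem rests on replacing embedded discs, so it applies with our definition of incompressibility.

Apply it to the remaining components in turn, one-sided ones first, each in the complement of those already placed. If a limit is a double cover or coincides with an earlier surface, use a nearby embedded copy. By Gauss–Bonnet, S then has area at most 2π|χ(S)| + 1 in the unmodified part of Z.

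We record two facts.

**(A) Every component of S ∩ Z has non-abelian image in π₁Z.**

Two-sided components are π₁-injective. Suppose a one-sided component has abelian image. In the universal cover of the modified metric, this group preserves a point, a geodesic or a boundary plane. If the component has boundary, the group preserves a boundary plane containing the lifted boundary.

The distance to this convex set is subharmonic on the minimal surface, and vanishes on its boundary. So it is constant. The surface therefore lies in ∂Z, or covers a sphere or a torus. Both are impossible.

**(B) The volume of G ∩ Z is bounded.**

Double G ∩ Y along its pairs of pants. The result is a Dehn filling of a manifold determined by M, so it has bounded simplicial volume [Th, Chapter 6].

The components of G ∩ Z have geodesic boundary. Their doubles are hyperbolic submanifolds of this double, bounded by tori. These tori are incompressible: each pair of pants that meets Z leaves Z only in three disjoint collars, so no frontier annulus has a boundary compression into the pants. The doubles are thus JSJ pieces, and (B) follows.

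Now apply Lemma 5 so that S meets the 1-skeleton of X₀ in boundedly many points. By (B), and because the geodesic pants have bounded area, only boundedly many edges meet G. Call these edges *used*. Also call an edge used if it meets S now or after any of the following swaps.

First remove, by innermost swaps, the curves of S ∩ ∂X₀ that are trivial in ∂X₀. Each such curve crosses boundedly many edges of a flat torus. So the disc it bounds contains boundedly many vertices, and pushing the disc off the torus creates boundedly many new intersections with edges. Only boundedly many of these curves meet an edge at all.

Next perform swaps along discs in faces, and along compressing discs inside tetrahedra or tubes. Each lowers, lexicographically, the number of intersections with edges and the number of circles in faces. At the end, S meets the tetrahedra in boundedly many discs in total, and meets the tubes incompressibly.

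Boundedly many edges are used. Call the others *free*. A swap changes the side of S on which a point lies only inside a ball whose boundary misses the free edges. Hence:

**(3)** A connected graph of free edges lies in W or in a ball in Y.

Let X be the union of X₀ and the tubes whose boundaries meet S in meridians. These tubes meet S in meridian discs, and their meridians have bounded combinatorial length. All curves of S ∩ ∂X are nontrivial in π₁Z, so X is clean. The remaining thin parts are clean and Seifert, so they are not negative. Hence every component of X is negative, and every component of S outside X has χ = 0.

It follows that F ∩ X₀ contains a full multicurve Δ. The discs of S ∩ X₀ have boundedly many combinatorial arrangements. So, after an isotopy preserving every simplex, we can choose Δ with the following properties:

- Δ has bounded length;
- Δ lies at distance more than δ from ∂X₀ and from the 1-skeleton, where 1/δ is bounded and δ is less than the injectivity radius along Δ.

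No bound so far depends on L. We now return to the complete metric on Z.

### Step 2. The counting argument

Call an edge loop in X₀ *n-simple* if it is a concatenation of at most n paths, each of which is a single edge or lies in ∂X₀.

**Lemma 12.** There is a bounded C₁, independent of L, with the following property. Let Σ be either a closed singular surface in N, in which case put n = 1, or a singular disc in N bounded by an n-simple loop γ ⊂ int W. Put x = χ₋(Σ) + n, and suppose

L > 4C₁(C₀ + 1)x.

Then k(Σ) ≤ C₀x. In the disc case, γ is null-homotopic in W.

*Proof.* Put k = k(Σ), and take a descendant meeting J in k points. Its intersection with Y has χ₋ ≤ χ₋(Σ) + k.

In the disc case, homotope γ to a geodesic n-gon. The track of a single edge has area at most κ. The track of a path in ∂X₀ stays in a convex thin part, away from Δ.

Apply Lemma 6(a) in Y. In the disc case, do this with the n-gon as boundary, and then reattach the track. Next apply Lemma 5 to Δ; this does not move γ. We obtain a descendant meeting J ∪ Δ in at most C₁(k + x) points, with C₁ bounded.

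Taking Q thin, this descendant meets Π(Δ) in at most 2C₁(k + x) points. Make it transverse to ∂Q, and compress away all intersection curves that are null-homotopic in ∂Q. Call the result Σ′. No crossings with Π(Δ) have been added.

Cut Σ′ along ∂Q. No part in Q is a disc, since ∂Q is incompressible. Let b be the number of parts in W that are discs with boundary on ∂Q. By (2),

bL ≤ 2C₁(k + x).

Additivity of the Euler characteristic gives χ₋(Σ′ ∩ Q) ≤ x + b. So by (1),

k ≤ C₀(x + b).

Combining the two inequalities gives

b ≤ 2C₁(C₀ + 1)(x + b)/L < (x + b)/(2x).

If b ≥ 1, the right side is at most b, which is absurd. So b = 0, and k ≤ C₀x.

In the disc case, the component of Σ′ bounded by γ is a disc. It misses ∂Q, since an innermost intersection curve would bound a disc part. So it lies in W. ∎

### Step 3. Bounding the volume

Let Σ be the surface of Lemma 7, and take L large enough for Lemma 12 to apply to it. By Lemmas 12, 6(a) and 5, some descendant of Σ meets the 1-skeleton of X₀ in boundedly many points. Declare the edges it meets to be used as well. The bound on the number of used edges is still independent of L.

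From now on, let Z, X₀ and X refer to a single component. Let B be the union of the tetrahedra having a used edge. The number |B| of these tetrahedra is bounded.

Add to B all thin parts that meet it. The resulting set contains S ∩ Z. By (A), one of its components, B₀, has non-abelian image in π₁Z. Let Ω be the closure of Z − B₀, and put Φ = B₀ ∩ Ω.

**Every component of Φ has abelian image in π₁Z.**

Every edge of Φ lies in a tetrahedron outside B, so it is free. The complex Φ is a union of boundedly many simplices of B and boundedly many connected subcomplexes of ∂X₀. So the fundamental group of each component is generated by n₀-simple loops, where n₀ is bounded independently of L.

Let a and b be two such generators. By (3), we may assume they lie in W. They miss a descendant of Σ, so w(a,b) is null-homotopic in N by Lemma 7. The word w has length at most 1200, so this loop is 1200n₀-simple.

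**We now fix L**, large enough for Lemma 12 to apply both to Σ and to discs with n = 1200n₀. Then w(a,b) is trivial in π₁W, hence in π₁Y, and hence in π₁Z. So a and b commute in π₁Z.

**Every component of Ω has abelian image in π₁Z.**

The components of the preimages of B₀ and Ω in H³ are the vertices of a tree, whose edges are the components of the preimage of Φ. The group π₁Z acts on this tree with abelian edge stabilisers, and each cusp subgroup fixes a vertex.

Such an action has a global fixed vertex. Indeed, it has a dual closed incompressible surface whose components have abelian fundamental groups, and in Z these can only be boundary-parallel tori.

The stabiliser of any other vertex fixes an edge, and so is abelian. The global fixed vertex must therefore lie over B₀, and the assertion follows.

**The volume of Z is bounded.**

Cone off each boundary torus of X₀. Straighten the simplices of the resulting complex equivariantly, sending each cone point to a point of ∂H³ fixed by the group of its thin part. The signed volumes of the straight simplices add up to vol(Z). This sum does not depend on the equivariant placement of the vertices in H³ ∪ ∂H³ [Th, Chapter 6; Fr].

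The group of each component of Ω is abelian, so it fixes a point of ∂H³. Place all vertices of that component at this point, equivariantly, including its cone points. Every simplex now degenerates, except possibly the tetrahedra of B and the cones on their faces. Therefore

vol(Z) ≤ 5v₃|B|,

where v₃ is the volume of a regular ideal tetrahedron.

So X₀ has boundedly many tetrahedra. The surface S meets them in boundedly many discs, and the tubes added to form X have bounded meridians. Thus (X, S ∩ X) is bounded. The submanifold X is clean and negative, and misses the torus components of S. Lemma 10 gives an improvement.

This completes the proof of Proposition 3, and hence of Theorem 1. ∎
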